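\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbp{\mathbb P}
\def\bbz{\mathbb Z}
\def\bbq{\mathbb Q}
\def\calo{\mathcal O}
\def\calm{\mathcal M}
\def\calx{\mathcal X}
\def\caly{\mathcal Y}
\def\cale{\mathcal E}
\def\calf{\mathcal F}
\def\calq{\mathcal Q}
\def\lra{\longrightarrow}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Level Two Structures and Kodaira Dimensions]
{Singular Fibers, Level Two Structures and Kodaira Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calm_g[2]$ be the moduli space of curves of genus $g\geq 150$
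with a level two structure. Then every subvariety of $\calm_g[2]$ of
dimension at least $2g$ is of general type. The bound is sharp: in
dimension $2g-1$ the exceptions are exactly the components of the
hyperelliptic locus, which are rational. The proof rests on a canonical
class inequality for families of curves with at least $2g-3$ moduli.
\end{abstract}

\maketitle

\section{Introduction}
All varieties are complex unless a number field is mentioned. A
non-isotrivial family of curves of genus $g\geq 2$ over a base with
little positivity must have many singular fibers. For semi-stable
families over $\bbp^1$, Beauville \cite{bea} showed that there are at
least $4$, and Tan \cite{tan} that there are at least $5$. The bound
rises to $6$ if the total space has non-negative Kodaira dimension
\cite{ttz}, and Lu, Tan and Zuo \cite{ltz} raised it to $7$ for surfaces
of general type.

A basic question in this circle of ideas is how many moduli such a
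family can have when its base is rational, uniruled, or merely not of
general type. For $g\geq 24$ it has fewer than $3g-3$, since $\calm_g$
is of general type \cite{hm,eh}. The problem of finding the largest
dimension of a uniruled or unirational subvariety of $\calm_g$ is posed
in \cite{cc}, where it is attributed to Schreyer. The pentagonal locus
shows that this dimension is at least $2g+5$ for large $g$ \cite{ac}.
Recently Farkas \cite[Corollary\,1.4]{far} proved that it is at most
$3g-4-\lfloor (g-1)/1250\rfloor$ for $g\geq 1250$.

The purpose of this note is to solve the problem exactly, in large
genus, for curves with a level two structure. Let $\calm_g[2]$ be the
coarse moduli space of smooth curves together with a symplectic basis of
the $2$-torsion of the Jacobian. Subvarieties are irreducible, and a
variety is of general type if a smooth projective model of it is.

\begin{theorem}\label{thm-main}
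Let $g\geq 150$. Every subvariety of $\calm_g[2]$ of dimension at least
$2g$ is of general type. A subvariety of dimension $2g-1$ fails to be of
general type if and only if it is a component of the hyperelliptic
locus.
\end{theorem}

The components of the hyperelliptic locus are rational. Hence the
largest dimension of a rational, a unirational or a uniruled subvariety
of $\calm_g[2]$ is $2g-1$ in each case. Some hypothesis on $g$ is
needed, because $\calm_3[2]$ is rational of dimension $6$ \cite{do}. For
levels which are large compared with $g$ the problem disappears, as all
subvarieties are then of general type \cite{bru}.

Theorem \ref{thm-main} follows from a statement about families.

\begin{theorem}\label{thm-family}
Let $f:\,X\to U$ be a family of smooth curves of genus $g\geq 150$ over
a smooth variety of dimension $n\geq 2g-3$, with generically finite
moduli map. Assume that the local system $R^1f_*(\bbz/2)$ is constant
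and that a general fiber has no involution. Then $U$ is of general type.
\end{theorem}

It has the following conditional consequence in arithmetic.

\begin{corollary}\label{cor-lang}
Assume the Bombieri--Lang conjecture. Let $g\geq 150$, and let $k$ be a
number field. Consider the curves of genus $g$ over $k$ whose Jacobians
have all their $2$-torsion points defined over $k$. Their Zariski
closure in $\calm_g$ is the union of the hyperelliptic locus and a
closed set of dimension at most $2g-2$.
\end{corollary}

Our main tool holds in every genus and needs no level structure. Let $Y$
be a smooth projective variety, $D=\sum D_j$ a reduced divisor, and $f$
a family of smooth curves of genus $g\geq 2$ over $Y\setminus D$. Denote
by $\kappa_1$ the pull-back to $Y$ of Mumford's class on
$\overline\calm_g$. If $f$ extends, without base change, to a stable
family over a general point of $D_j=\{t=0\}$, then the total space has a
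local equation $xy=t^{k_q}$ at each node $q$ of the fiber. In this case
we say that $f$ is \emph{stable along} $D_j$, call $k_q$ the
\emph{thickness} of $q$, and put $e_j=\sum_q 1/k_q$.

\begin{theorem}\label{thm-cci}
Assume that the moduli map of $f$ is generically finite and that
$n=\dim Y\geq 2g-3$. Write $D=D'+D''$, where $f$ is stable along each
component of $D'$. Then the class
$$(4g-4)(K_Y+D'')+2(n+1)\sum_{D_j\subseteq D'}e_jD_j-n\,\kappa_1$$
is pseudo-effective. In particular, so is $(4g-4)(K_Y+D)-n\,\kappa_1$.
\end{theorem}

Over a curve, Vojta's canonical class inequality \cite{voj} bounds
$\kappa_1$ by $(2g-2)(K_Y+D)$. In Theorem \ref{thm-cci} the factor
$2g-2$ drops to $(4g-4)/n$, which is less than $2$ once $n\geq 2g-1$.
The numbers $e_j$ are those occurring in the inequalities of Miyaoka
\cite{miy} and Tan \cite{tan}. There they have the coefficient $3$, and
here, after division by $n$, the coefficient $2+2/n$. This gain is what
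makes the exact threshold in Theorem \ref{thm-main} accessible.

We do not settle the problem for $\calm_g$ without level structure;
Remark \ref{rem-last} explains where the method stops. Nor do we treat
the range $4\leq g<150$.

In Section \ref{sec-2} we prove Theorem \ref{thm-cci}. In Section
\ref{sec-3} we combine it with three slope inequalities to prove the
other statements.

\section{Canonical class inequality}\label{sec-2}
In this section we prove Theorem \ref{thm-cci}. The point is that the
cotangent bundle of the total space is semi-stable on a general fiber as
soon as the family has $2g-3$ moduli. Moriwaki's relative Bogomolov
inequality can then be applied to it.

\subsection{Preliminaries}
For $\bbq$-divisor classes on $Y$ we write $A\succeq B$ if $A-B$ is
pseudo-effective. Divisor classes and their sections do not change when
a closed subset of codimension at least two is removed from $Y$. We
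remove such subsets whenever convenient, and denote what remains by
$Y^0$.

We may assume that the moduli map to $\overline\calm_g$ is defined on
$Y^0$. Let $\lambda$, $\kappa_1$ and $\delta=\sum_{i\geq 0}\delta_i$ be
the pull-backs of the usual classes, and put
$\delta^{\rm s}=\sum_{i\geq 1}\delta_i$. Noether's formula reads
\begin{equation}\label{eqn-noether}
12\lambda=\kappa_1+\delta.
\end{equation}
Both $\delta$ and $\delta^{\rm s}$ are effective $\bbq$-divisors
supported on $D$. If $f$ becomes stable along $D_j$ after a base change
of order $m$, then the coefficient of $D_j$ in $\delta$ is
$\frac1m\sum_q k_q$. For $\delta^{\rm s}$ one sums only over the
separating nodes.

For a locally free sheaf $\calf$ of rank $r$, put
$$\dis(\calf)=2r\,c_2(\calf)-(r-1)c_1(\calf)^2
=c_1(\calf)^2-2r\ch_2(\calf).$$
We use Moriwaki's theorem in the following form.

\begin{theorem}[{\cite[Theorem\,A]{mor}}]\label{thm-mor}
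Let $\pi:\,\calx\to Y^0$ be a surjective projective morphism of
varieties whose generic fiber is a smooth curve. Let $\calf$ be a
locally free sheaf on $\calx$ which is semi-stable on each component of
the geometric generic fiber. Then $\pi_*\dis(\calf)\succeq 0$.
\end{theorem}

Moriwaki works over a smooth quasi-projective base and proves weak
positivity at the generic point, which gives pseudo-effectivity on $Y$.
We apply the theorem also when $\calx$ is an integral separated
Deligne--Mumford stack with trivial generic stabilizer, whose coarse
space is projective over $Y^0$. This case follows by pulling $\calf$
back along a finite surjection from a normal variety to $\calx$
\cite[Proposition\,2.6]{vis}. Indeed, semi-stability on a curve is
preserved by finite pull-back, and $\pi_*\dis(\calf)$ is multiplied by
the degree.

Extensions of the kind in the next lemma appear in the Brill--Noether
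theory of bundles of small slope \cite{bgn}. What matters here is that
the subspace $V$ is arbitrary.

\begin{lemma}\label{lem-ss}
Let $C$ be a smooth projective curve of genus $g\geq 2$, and let
$V\subseteq H^1(C,T_C)$ be a subspace of dimension $n\geq 2g-3$. Then
the middle term of the corresponding extension
$$0\lra V^\vee\otimes\calo_C\lra\cale\lra\omega_C\lra 0$$
is semi-stable.
\end{lemma}
\begin{proof}
The slope of $\cale$ is $\mu(\cale)=(2g-2)/(n+1)$, so
$0<\mu(\cale)\leq 1$. The coboundary map of the dual sequence is the
inclusion of $V$ in $H^1(C,T_C)$. Hence $H^0(C,\cale^\vee)=0$.

Let $\mathcal G\subsetneq\cale$ be a subbundle of positive degree, and
let $\calq=\cale/\mathcal G$ have rank $q$. Since $\mathcal G$ is not
contained in the trivial bundle $V^\vee\otimes\calo_C$, the map
$V^\vee\otimes\calo_C\to\calq$ is generically surjective. Thus there is
an injection $\calo_C^{\oplus q}\to\calq$. Dualizing gives
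$$0\lra\calq^\vee\lra\calo_C^{\oplus q}\lra\mathcal T\lra 0,$$
where $\mathcal T$ is a torsion sheaf of length $\deg\calq$. As
$H^0(\calq^\vee)\subseteq H^0(\cale^\vee)=0$, we get $q\leq\deg\calq$.
So $\mu(\calq)\geq 1\geq\mu(\cale)$, and $\mathcal G$ does not
destabilize $\cale$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cci}}
We may assume that $D\cap Y^0$ is smooth. Let $\caly\to Y^0$ be a root
stack along $D''$, of an order for which $f$ extends to a family of
stable curves over $\caly$. After removing a further subset of
codimension two, the total space has a local equation $xy=t^k$ at each
node of a fiber.

Along the nodes lying over $D'$, we replace the total space by the
smooth stack with charts
$$\big[\{uv=t\}/\mu_k\big],\qquad x=u^k,\quad y=v^k,\quad
\zeta\cdot(u,v)=(\zeta u,\zeta^{-1}v).$$
Call the result $\calx$, and let $\pi:\,\calx\to Y^0$ be the projection.
The relative dualizing sheaf $\omega$ of $\calx\to\caly$ is the
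pull-back of that of the stable family. Hence
$\pi_*(\omega^2)=\kappa_1$. Let $\Sigma\subseteq\calx$ be the locus of
nodes over $D'$. It is given by $u=v=0$ in the charts above, where it
has stabilizer $\mu_k$. Therefore
$$\pi_*[\Sigma]=\sum_{D_j\subseteq D'}e_jD_j.$$

Let $\calf$ be the sheaf of differentials on $\calx$ with logarithmic
poles along $\pi^{-1}(D'')$. It is locally free of rank $n+1$, because
$\calx$ is smooth away from $\pi^{-1}(D'')$ and toroidal along it. The
sheaf of logarithmic differentials of $\caly$ is the pull-back of
$\Omega^1_Y(\log D'')$. We thus have an exact sequence
\begin{equation}\label{eqn-taut}
0\lra\pi^*\Omega^1_Y(\log D'')\lra\calf\lra
\omega\otimes\mathcal I_\Sigma\lra 0.
\end{equation}
Near $\Sigma$, this is the usual sequence of differentials of the map
$t=uv$.

Put $L=K_Y+D''$. By \eqref{eqn-taut},
$$c_1(\calf)=\omega+\pi^*L,\qquad
c_2(\calf)=\pi^*c_2\big(\Omega^1_Y(\log D'')\big)
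+\omega\cdot\pi^*L+[\Sigma].$$
Pushing forward, one finds
$$\pi_*\big(c_1(\calf)^2\big)=\kappa_1+(4g-4)L,\qquad
\pi_*c_2(\calf)=(2g-2)L+\pi_*[\Sigma],$$
and so
$$\pi_*\dis(\calf)=(4g-4)L+2(n+1)\,\pi_*[\Sigma]-n\,\kappa_1.$$

Since the moduli map is generically finite, the Kodaira--Spencer map is
injective at the generic point of $Y$. The restriction of
\eqref{eqn-taut} to the geometric generic fiber is therefore an
extension as in Lemma \ref{lem-ss}, and $\calf$ is semi-stable on that
fiber. The assertion follows from Theorem \ref{thm-mor}.
\qed

\section{Slope inequalities}\label{sec-3}
In this section we prove Theorems \ref{thm-main} and \ref{thm-family}.
In view of Theorem \ref{thm-cci}, the task is to bound the boundary
divisor in terms of $\kappa_1$. We first determine the singular fibers
which a level two structure allows.

\subsection{Singular fibers in level two}

\begin{lemma}\label{lem-types}
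Consider a degeneration of smooth curves of genus $g\geq 2$ over a
punctured disc, whose monodromy $h$ acts trivially on $H_1(F,\bbz/2)$,
where $F$ is a smooth fiber. Then it becomes stable after the base
change of order two. Let $C_0$ be the stable limit, and $\sigma$ the
automorphism of $C_0$ induced by the deck transformation. One of the
following holds.
\begin{enumerate}
\item[(S)] $C_0$ has a separating node.
\item[(H)] $C_0$ has no separating node, and $\sigma$ acts as $-1$ on
$H^0(C_0,\omega_{C_0})$.
\end{enumerate}
In the remaining cases $C_0$ has no separating node and the family is
stable without base change.
\begin{enumerate}
\item[(O)] $C_0$ is smooth.
\item[(N)] $C_0$ has exactly one node, and its thickness is $2$.
\item[(P)] $C_0$ consists of two smooth curves of positive genus meeting
in two nodes, each of thickness $1$.
\item[(T)] The sum of the thicknesses is at least $4$.
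\end{enumerate}
\end{lemma}
\begin{proof}
An eigenvalue $\zeta$ of $h$ on $H_1(F,\bbz)$ is a root of unity for
which $(\zeta-1)/2$ is an algebraic integer. So $\zeta=\pm1$, and $h^2$
is unipotent. Unipotent monodromy implies stable reduction
\cite[Theorem\,2.4]{dm}, which gives the first assertion.

Assume from now on that $C_0$ has no separating node, so that its dual
graph $\Gamma$ has no bridge. We claim that $\sigma$ acts on
$H_1(C_0,\bbq)$ as $+1$ or as $-1$.

Let $C_v$ be the normalization of the component belonging to a vertex
$v$. We represent $h$ by a homeomorphism which permutes annuli around
the vanishing cycles, and which agrees with $\sigma$ on their
complement. Here the complement is identified with the union of the
$C_v$, minus small discs around the preimages of the nodes.

Since $H_1(F,\bbz/2)$ surjects onto $H_1(C_0,\bbz/2)$, the automorphism
$\sigma$ acts trivially on $H_1(\Gamma,\bbz/2)$ and on
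$\bigoplus_v H_1(C_v,\bbz/2)$. It follows that $\sigma$ maps each
circuit $c$ of $\Gamma$ to itself, and so multiplies its class by a sign
$\varepsilon(c)$. It also follows that $\sigma$ preserves each $C_v$ of
positive genus. On $H_1(C_v,\bbz)$ the projector $(1+\sigma)/2$ is
integral. A Jacobian is indecomposable as a principally polarized
abelian variety, so $\sigma$ acts on $H_1(C_v,\bbz)$ by a sign
$\varepsilon(v)$. We compare these signs in three steps.

(a) \emph{All circuits in a block of $\Gamma$ have the same sign.} A
block is a loop or a $2$-connected graph. The three circuits of a theta
subgraph are pairwise independent and satisfy a linear relation, so they
have the same sign. A $2$-connected graph is built from a circuit by
adding ears, and each new ear forms a theta subgraph with a circuit
already present. By induction, $\sigma$ acts by a single sign on the
homology of the block.

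(b) \emph{If a circuit $c$ passes through $v$ and $g(C_v)>0$, then
$\varepsilon(c)=\varepsilon(v)$.} Let $p\neq q$ be the points of $C_v$
at which $c$ enters and leaves. They are fixed by $\sigma$ if
$\varepsilon(c)=1$, and exchanged if $\varepsilon(c)=-1$. Suppose that
$\varepsilon(v)=-\varepsilon(c)$, and let $\alpha$ be an arc in $C_v$
from $p$ to $q$. Then $\beta=\alpha+\varepsilon(v)\sigma(\alpha)$ is a
closed curve, and $\int_\beta\eta=2\int_\alpha\eta$ for every
holomorphic form $\eta$ on $C_v$. As $q-p\neq 0$ in the Jacobian,
$\beta$ is nonzero in $H_1(C_v,\bbz/2)$. So $\beta$ has odd intersection
number with some loop $\gamma$ in $C_v$ avoiding the discs. Let
$\hat c\subseteq F$ be a closed curve which follows $c$ and crosses
$C_v$ along $\alpha$. Then $\hat c+h(\hat c)$ has odd intersection
number with $\gamma$. This is impossible, since $\hat c+h(\hat c)$ is
zero in $H_1(F,\bbz/2)$.

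(c) \emph{Two blocks meeting at a vertex $v$ with $g(C_v)=0$ have the
same sign.} Otherwise there are circuits $c$ and $c'$ meeting only at
$v$, with $\varepsilon(c)=1$ and $\varepsilon(c')=-1$. Then $\sigma$
preserves $C_v\cong\bbp^1$. It fixes the two points belonging to $c$ and
exchanges the two belonging to $c'$. In a suitable coordinate
$\sigma(z)=-z$, and these pairs are $\{0,\infty\}$ and $\{\pm\sqrt{-1}\}$.
Choose closed curves $\hat c,\hat c'\subseteq F$ following $c,c'$, with
$\hat c$ crossing $C_v$ along a ray from $0$ to $\infty$. The cycle
$\hat c+h(\hat c)$ meets $\hat c'$ only in $C_v$. There it is a line
through $0$ which separates the two ends of $\hat c'$. The intersection
number is odd, and we get the same contradiction.

Since $\Gamma$ is connected and has no bridge, (a), (b) and (c) show
that all signs agree. This proves the claim.

The space $H^0(C_0,\omega_{C_0})$ is an extension of
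$H_1(\Gamma,\mathbb C)$ by $\bigoplus_vH^0(C_v,\omega_{C_v})$. So if the
sign is $-1$, we are in case (H). If it is $+1$, then $h$ is unipotent
and the family is stable without base change. By the Picard--Lefschetz
formula, the hypothesis on $h$ then says that the form
$$(c,c')\longmapsto\sum_q k_q\,c_q\,c'_q$$
on $H_1(\Gamma,\bbz)$ takes only even values. In particular, if the edge
$q$ is given length $k_q$, every circuit has even length. A graph
without bridges which has this property and total length at most $3$ is
a point, a loop of length $2$, or a pair of vertices joined by two or
three edges of length $1$. In the case of three edges, two distinct
circuits have pairing $\pm1$, which is excluded. This leaves the cases
(O), (N), (P) and (T).
\end{proof}

\begin{lemma}\label{lem-H}
In case {\rm (H)}, the cokernel of the multiplication map
$$\Sym^2H^0(C_0,\omega_{C_0})\lra H^0(C_0,\omega_{C_0}^{\otimes 2})$$
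has dimension at least $g-2$.
\end{lemma}
\begin{proof}
As there is no separating node, $\omega_{C_0}$ is globally generated
\cite{cat}. All its sections are anti-invariant. Hence $\sigma$ is not
the identity on any component, the quotient $R=C_0/\sigma$ has
arithmetic genus zero, and the canonical map factors through $R$. Thus
$\omega_{C_0}$ and its sections come from a globally generated line
bundle $A$ of degree $g-1$ on $R$. The image of the multiplication map
has dimension at most $h^0(R,A^{\otimes2})=2g-1$, while the target has
dimension $3g-3$.
\end{proof}

\subsection{Three lower bounds for $\kappa_1$}
Let $f$ be as in Theorem \ref{thm-family}. Shrink $U$ so that no fiber
has an involution. Choose a smooth projective compactification $Y$ such
that $D=Y\setminus U$ is a divisor and the moduli map extends to a
morphism $Y\to\overline\calm_g$. Each component of $D$ has one of the
types of Lemma \ref{lem-types}, and accordingly we write
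$$D=D_{\rm S}+D_{\rm H}+D_{\rm O}+D_{\rm N}+D_{\rm P}+D_{\rm T}.$$
By that lemma we have inequalities of effective $\bbq$-divisors
\begin{equation}\label{eqn-delta}
\delta\geq 2D_{\rm N}+2D_{\rm P}+4D_{\rm T}+\tfrac12D_{\rm S},\qquad
\delta^{\rm s}\geq\tfrac12D_{\rm S}.
\end{equation}

The first bound is due to Moriwaki. By \cite[Theorem\,B]{mor}, the class
$(8g+4)\lambda-g\delta_0-\sum_{i\geq1}4i(g-i)\delta_i$ on
$\overline\calm_g$ is weakly positive over $\calm_g$. Its pull-back to
$Y$ is therefore pseudo-effective. Using \eqref{eqn-noether} and
$i(g-i)\geq g-1$, we obtain
\begin{equation}\label{eqn-I1}
(2g+1)\,\kappa_1\succeq(g-1)\,\delta+(9g-12)\,\delta^{\rm s}.
\end{equation}

This does not give enough along $D_{\rm P}$. The second bound comes from
Moriwaki's method, with an extra modification along the fibers of type
(P). The gain at such a fiber is the one predicted by the formula of
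Cornalba and Harris \cite{ch} for hyperelliptic families.

\begin{proposition}\label{prop-I2}
We have
\begin{equation}\label{eqn-I2}
(2g+1)\,\kappa_1\succeq(g-1)\,\delta+(3g-3)D_{\rm S}+(6g-12)D_{\rm P}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that the two components of a fiber of type (P) are not
exchanged by the monodromy along $D_{\rm P}$. Indeed, by weak
approximation this can be arranged on a double cover of $Y^0$ which is
\'etale over the generic points of $D$. One then computes on the cover
and pushes forward.

Let $\caly\to Y^0$ be the square root stack along
$D_{\rm S}+D_{\rm H}$. Let $\calx\to\caly$ be the minimal resolution of
the stable family, $\omega$ its relative dualizing sheaf, and
$\pi:\,\calx\to Y^0$ the projection. Let $\mathbb E$ be the pull-back of
the Hodge bundle to $\calx$. Evaluation of sections gives an exact
sequence
$$0\lra M\lra\mathbb E\lra\omega(-Z)\otimes\mathcal I_W\lra 0.$$
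Here $Z$ is a vertical effective divisor containing no whole fiber, and
$W$ has codimension at least two. The sheaf $M$ is reflexive of rank
$g-1$. It is locally free outside codimension three, so we may assume it
is locally free. It is semi-stable on every smooth fiber by \cite{pr}.
Modulo classes pulled back from codimension two on the base,
$$c_1(M)=\pi^*\lambda-(\omega-Z),\qquad
\ch_2(M)=-\tfrac12(\omega-Z)^2+[W].$$
Hence
$$\pi_*\dis(M)=g\kappa_1-(4g-4)\lambda
-g\,\pi_*(2\omega\cdot Z-Z^2)-(2g-2)\,\pi_*[W].$$

The last two terms are computed on discs in $\caly$ transverse to the
boundary. If $Z\neq 0$ over such a disc, then $\omega\cdot Z\geq 0$,
$Z^2<0$ and $\omega\cdot Z\equiv Z^2\pmod 2$. Thus
$2\omega\cdot Z-Z^2\geq 2$. A separating node is a base point of
$\omega$, so over each component of $D_{\rm S}$ either $Z$ or $W$ is
nonempty. The reduced preimage of $D_{\rm S}$ in $\caly$ has class
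$\frac12D_{\rm S}$. It follows that
\begin{equation}\label{eqn-disM}
g\kappa_1-(4g-4)\lambda-(g-1)D_{\rm S}\succeq\pi_*\dis(M).
\end{equation}

Now let $C_1\cup C_2$ be a fiber of type (P), with genera $i,j\geq 1$
and $i+j=g-1$. On this fiber $\omega$ is globally generated, and its
sections restrict onto the space $H^0(C_1,\omega|_{C_1})$ of dimension
$i+1$. So $M|_{C_1}$ surjects onto the bundle
$$M_1=\ker\big(H^0(C_1,\omega|_{C_1})\otimes\calo_{C_1}\to
\omega|_{C_1}\big),$$
which has rank $i$ and degree $-2i$. Let $M'\subseteq M$ be the kernel
of the map to these quotients, taken over all components of $D_{\rm P}$.
It is locally free. Near the fiber in question,
$$c_1(M')=c_1(M)-iC_1,\qquad
\ch_2(M')=\ch_2(M)-\big(\deg M_1-\tfrac i2C_1^2\big).$$
Since $c_1(M)\cdot C_1=-2i$ and $C_1^2=-2$, the modification adds $2i^2$
to $c_1^2$ and adds $i$ to $\ch_2$. It therefore changes the
discriminant by
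$$2i^2-2(g-1)i=-2ij\leq-(2g-4).$$
Theorem \ref{thm-mor} applies to $M'$. Together with \eqref{eqn-disM} it
gives
$$g\kappa_1-(4g-4)\lambda\succeq(g-1)D_{\rm S}+(2g-4)D_{\rm P}.$$
By \eqref{eqn-noether}, three times the left side equals
$(2g+1)\kappa_1-(g-1)\delta$.
\end{proof}

Both bounds so far hold also for hyperelliptic families. The absence of
involutions enters in the third. Its proof follows the idea of Lu and
Zuo \cite{lz} of combining Xiao's method with the second multiplication
map; we also keep track of the cokernel of that map.

\begin{proposition}\label{prop-I3}
We have
\begin{equation}\label{eqn-I3}
(5g+15)\,\kappa_1\succeq(3g-3)\,\delta+(2g-2)(g-2)D_{\rm H}.
\end{equation}
\end{proposition}
\begin{proof}
First let $\varphi:\,S\to B$ be a semi-stable fibration of genus $g$
over a smooth projective curve, whose general fiber $F$ has no
involution. Write $\kappa_B$, $\lambda_B$, $\delta_B$ for its
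invariants, and put $E=\varphi_*\omega_{S/B}$. By Max Noether's theorem,
the cokernel of $\Sym^2E\to\varphi_*\omega_{S/B}^{\otimes2}$ has finite
length $\ell$. We show that
\begin{equation}\label{eqn-curve}
(5g+15)\kappa_B\geq(3g-3)\delta_B+(4g-4)\ell.
\end{equation}

Let $E_1\subset\cdots\subset E_m=E$ be the Harder--Narasimhan
filtration, with ranks $r_i$ and successive slopes
$\mu_1>\cdots>\mu_m$. Since $E$ is nef, $\mu_m\geq 0$. Put $\mu_{m+1}=0$
and $x_i=\mu_i-\mu_{i+1}\geq 0$, so that
$$\sum_i x_i=\mu_1,\qquad\sum_i r_ix_i=\lambda_B.$$
Let $d_i$ be the degree of the moving part of the linear system defined
by $E_i$ on $F$, and put $d_{m+1}=2g-2$. Xiao's inequality
\cite[Lemma\,2]{xiao} states that
$\kappa_B\geq\sum_i(d_i+d_{i+1})x_i$, and that the same holds for every
subsequence of the filtration. In particular,
\begin{equation}\label{eqn-xiao}
\kappa_B\geq 2\sum_i d_ix_i,\qquad\kappa_B\geq(2g-2)\mu_1.
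\end{equation}

Let $G_i$ be the image of $\Sym^2E_i$ in
$\varphi_*\omega_{S/B}^{\otimes2}$, let $\rho_i$ be its rank, and put
$G_0=0$. The sheaf $G_i/G_{i-1}$ is a quotient of $\Sym^2E_i$, so its
degree is at least $2\mu_i(\rho_i-\rho_{i-1})$. Since
$\deg\varphi_*\omega_{S/B}^{\otimes2}=\kappa_B+\lambda_B$, summation
gives
\begin{equation}\label{eqn-sym}
\kappa_B+\lambda_B-\ell\geq 2\sum_i\rho_ix_i.
\end{equation}

We claim that $d_i+\rho_i\geq 5r_i-5$. This is clear if $r_i=1$.
Otherwise $E_i$ maps $F$ onto a non-degenerate curve in $\bbp^{r_i-1}$.
The degree of this map is not $2$, because $F$ has no involution. If the
map is birational, then $d_i\geq 2r_i-2$ by Clifford's theorem, and
Castelnuovo's lemma gives
$$\rho_i\geq r_i+\min\{d_i,\,2r_i-3\}=3r_i-3.$$
If its degree is at least $3$, then $d_i\geq 3(r_i-1)$ and
$\rho_i\geq 2r_i-1$. The claim follows in both cases.

Adding \eqref{eqn-sym} to the first inequality of \eqref{eqn-xiao}, we
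get
$$2\kappa_B+\lambda_B-\ell\geq 10\lambda_B-10\mu_1
\geq 10\lambda_B-\frac{5\kappa_B}{g-1}.$$
Thus $(2g+3)\kappa_B\geq(g-1)(9\lambda_B+\ell)$. By
\eqref{eqn-noether}, this is \eqref{eqn-curve}.

Now choose a generically finite surjection $\nu:\,Y'\to Y$, with $Y'$
smooth and projective, over which $f$ extends to a stable family. Let
$H$ be the part of $\frac12\nu^*D_{\rm H}$ which is not contracted by
$\nu$. At a general point of $H$, the family is pulled back from the
base change of order two. So by Lemma \ref{lem-H}, the maximal minors of
the multiplication map on $Y'$ vanish on the divisor $(g-2)H$. For any
curve $B\to Y'$ whose image meets $\nu^{-1}(U)$, we therefore have
$\ell\geq(g-2)\,H\cdot B$. By \eqref{eqn-curve}, the class
$$\nu^*\big((5g+15)\kappa_1-(3g-3)\delta\big)-(4g-4)(g-2)H$$
has non-negative degree on every such curve. It is then pseudo-effective
by \cite[Theorem\,0.2]{bdpp}. Pushing forward to $Y$ gives
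\eqref{eqn-I3}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-family}}
We apply Theorem \ref{thm-cci} with
$$D'=D_{\rm O}+D_{\rm N},\qquad
D''=D_{\rm S}+D_{\rm H}+D_{\rm P}+D_{\rm T}.$$
Then $e_j=0$ along $D_{\rm O}$, and $e_j=\frac12$ along $D_{\rm N}$.
Since $n\geq 2g-3\geq 297$, we have
$$\frac{n+1}{n}<1.004,\qquad
\frac{4g-4}{n}\leq\frac{2(n+1)}{n}<2.008.$$
Dividing by $n$, we obtain
\begin{equation}\label{eqn-K}
\frac{4g-4}{n}\,K_Y\succeq\kappa_1-1.004\,D_{\rm N}-2.008\,D''.
\end{equation}

Divide each of \eqref{eqn-I1}, \eqref{eqn-I2} and \eqref{eqn-I3} by its
coefficient of $\kappa_1$. The coefficients on the right are then
increasing functions of $g$. Their values at $g=150$ give
$$\begin{aligned}
\kappa_1&\succeq 0.495\,\delta+4.445\,\delta^{\rm s},\\
\kappa_1&\succeq 0.495\,\delta+1.485\,D_{\rm S}+2.95\,D_{\rm P},\\
\kappa_1&\succeq 0.584\,\delta+57\,D_{\rm H}.
\end{aligned}$$
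Add these with the weights $0.569$, $0.345$ and $0.085$, and then use
\eqref{eqn-delta}:
$$\begin{aligned}
0.999\,\kappa_1&\succeq 0.502\,\delta+2.52\,\delta^{\rm s}
+0.51\,D_{\rm S}+1.01\,D_{\rm P}+4\,D_{\rm H}\\
&\succeq 1.004\,D_{\rm N}+2.008\,D_{\rm T}+2.014\,D_{\rm P}
+2.021\,D_{\rm S}+4\,D_{\rm H}\\
&\succeq 1.004\,D_{\rm N}+2.008\,D''.
\end{aligned}$$
Together with \eqref{eqn-K}, this yields
$$\frac{4g-4}{n}\,K_Y\succeq 0.001\,\kappa_1.$$
Mumford's class $12\lambda-\delta$ is ample on $\overline\calm_g$
\cite{ch}, and $Y\to\overline\calm_g$ is generically finite onto its
image. So $\kappa_1$ is big on $Y$, and therefore $K_Y$ is big.
\qed

\subsection{Proofs of Theorem \ref{thm-main} and Corollary
\ref{cor-lang}}
The hyperelliptic locus in $\calm_g$ has dimension $2g-1$. The
non-hyperelliptic curves with a nontrivial automorphism form a locus of
dimension at most $2g-2$ \cite{cor}. Let $Z\subseteq\calm_g[2]$ be a
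subvariety of dimension at least $2g-1$ which is not a component of the
hyperelliptic locus. Then a smooth dense open subset $U\subseteq Z$
parametrizes curves without nontrivial automorphisms. It carries a
universal family with a level two structure, and its moduli map is
quasi-finite. By Theorem \ref{thm-family}, $Z$ is of general type.

On a hyperelliptic curve, the $2$-torsion of the Jacobian is generated
by differences of Weierstrass points, and the symmetric group on the
$2g+2$ Weierstrass points acts faithfully on it. Hence each component of
the hyperelliptic locus in $\calm_g[2]$ is birational to
$\calm_{0,2g+2}$, which is rational (cf. \cite{do}). This proves Theorem
\ref{thm-main}.

The curves in Corollary \ref{cor-lang} define $k$-points of
$\calm_g[2]$. Each irreducible component of the closure of these points
has a dense set of $k$-points, and in particular is geometrically
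irreducible. By the Bombieri--Lang conjecture, a component of positive
dimension is not of general type. So it is a component of the
hyperelliptic locus or has dimension at most $2g-2$. Conversely, the
curves $y^2=\prod_{i=1}^{2g+2}(x-a_i)$ with distinct $a_i\in k$ have
rational $2$-torsion and are dense in the hyperelliptic locus.
\qed

\begin{remark}\label{rem-last}
The role of the level can be seen from a single non-separating node. In
level two it has thickness $2$, so it contributes $2$ to $\delta$ and
$\frac12$ to $e_j$. For large $g$, Theorem \ref{thm-cci} then asks that
$\kappa_1$ exceed about $\delta/2$, that is, that the slope
$\kappa_1/\lambda$ exceed about $4$. This is the asymptotic slope of
hyperelliptic families, which is why the result is sharp.

Without a level structure the node may have thickness $1$, and the same
argument asks for a slope above $8$. This fails, for instance, on the
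trigonal locus. Determining the threshold for $\calm_g$ itself thus
requires a further idea.
\end{remark}

\end{document}
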